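\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbt}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\mathrm{up}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\title[Non-uniqueness of inviscid limits away from vacuum]{Non-uniqueness of entropy solutions to the isentropic Euler system away from vacuum in the class of inviscid limits from Navier-Stokes systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every adiabatic exponent $\gamma\ge1$, we construct a bounded initial datum for the one-dimensional isentropic Euler system which gives rise to a continuum of entropy solutions. Each of them is a strong vanishing viscosity limit of solutions to the Navier-Stokes system with well-prepared data, for any smooth positive viscosity coefficient. This disproves the conjecture that entropy solutions are unique in the class of inviscid limits. No vacuum is involved: the initial density is as close to a constant as we wish. The datum is smooth except at one point, and for positive times the solutions are piecewise smooth with exactly two Lax shocks. The mechanism is a parametric resonance of the sound waves trapped between two strong shocks.
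\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper is about the limit $\nu\to0$ in the Navier-Stokes system for a barotropic gas in one space dimension. In the Lagrangian mass variable, the specific volume and the velocity obey
\beq\label{NS}
\left\{\begin{array}{l}
v^\nu_t-u^\nu_x=0,\\
u^\nu_t+p(v^\nu)_x=\nu\Big(\dfrac{\mu(v^\nu)}{v^\nu}u^\nu_x\Big)_x.
\end{array}\right.
\eeq
The pressure is polytropic or isothermal,
\[
p(v)=v^{-\gamma},\qquad\gamma\ge1,
\]
and $\mu$ is any smooth positive function on $(0,\infty)$. Constant viscosity and all power laws are thus allowed. Setting $\nu=0$ gives the isentropic Euler system for $U=(v,u)$:
\beq\label{Euler}
\left\{\begin{array}{l}
v_t-u_x=0,\\
u_t+p(v)_x=0.
\end{array}\right.
\eeq

Entropy solutions of isentropic gas dynamics with large data are obtained as viscous limits; see DiPerna \cite{Di} and Lions-Perthame-Souganidis \cite{LPS} for artificial viscosity, and Chen-Perepelitsa \cite{CP} for physical viscosity. These proofs use compactness and leave uniqueness open. Kang and Vasseur \cite{KV} state the following conjecture: \emph{the Euler system has only one entropy solution in the class of vanishing viscosity limits from the Navier-Stokes system.} They prove it when the datum is a weak shock. It was then proved for two weak shocks \cite{KV2}, and for small $BV$ data by Chen-Kang-Vasseur \cite{CKV}. Single shocks of any strength are the subject of the recent preprint \cite{Arb}. For artificial viscosity and small $BV$ data, uniqueness of the limit is the theorem of Bianchini-Bressan \cite{BB}.

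For the inviscid system, small $BV$ solutions are unique in wide classes \cite{BDL,CKrV}. Beyond $BV$, Bressan-Marconi-Vaidya \cite{BMV} and Cheng-Faile-Krupa \cite{CFK} prove uniqueness of Glimm-Lax solutions \cite{GL} whose data have small amplitude and some fractional regularity. Whether viscous limits are unique for bounded data is raised again in \cite{BMV}. In the opposite direction, convex integration produces non-uniqueness in several space dimensions \cite{CDK}, and has been carried out for certain one-dimensional systems \cite{CVY,Kr}. Those solutions are very irregular, and it is natural to hope that viscosity rules them out.

We show that the conjecture is false for every $\gamma\ge1$, even though the data are bounded and far from vacuum, and the solutions have only two shocks.

Recall that a discontinuity with speed $\sigma$, left state $U_-$ and right state $U_+$ is a \emph{Lax shock} if
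\beq\label{RH}
[u]=-\sigma[v],\qquad [p(v)]=\sigma[u],\qquad \sigma[v]>0,
\eeq
where $[g]:=g_+-g_-$. Since $p$ is convex, such a shock satisfies the Lax inequalities, as well as the entropy inequality for every convex entropy (see \cite[Chapter 8]{Daf}). We call a solution \emph{piecewise $C^6$} if it is $C^6$ up to both sides of finitely many disjoint $C^7$ curves $x=X_i(t)$, each of which is a Lax shock.

\subsection{Main results}
A \emph{strong solution} of \eqref{NS} on $[0,T]$ is one for which $v^\nu$ and $1/v^\nu$ are bounded, and
\[
U^\nu-\underline U\in C([0,T];H^1(\bbr)),\qquad u^\nu-\underline u\in L^2(0,T;H^2(\bbr)),
\]
for some smooth $\underline U(x)$ which is constant near $\pm\infty$.

\begin{definition}\label{def}
A function $U$ on $[0,T]\times\bbr$ is an inviscid limit with datum $U_0$ if, for all small $\nu>0$, there is a strong solution $U^\nu$ of \eqref{NS} on $[0,T]$ such that $C^{-1}\le v^\nu\le C$ with $C$ independent of $\nu$, and
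\begin{gather}
\lim_{\nu\to0}\Big(\|U^\nu(0)-U_0\|_{L^1\cap L^2(\bbr)}+\nu\|\partial_xv^\nu(0)\|_{L^2(\bbr)}\Big)=0,\label{prep}\\
\lim_{\nu\to0}\ \sup_{0\le t\le T}\|U^\nu(t)-U(t)\|_{L^2(\bbr)}=0.\label{conv}
\end{gather}
\end{definition}

Condition \eqref{prep} says that the data are well prepared, in the manner of \cite{KV,CKV}. Condition \eqref{conv} is stronger than the weak convergence of a subsequence required there. Our main result is the following.

\begin{theorem}\label{thm_inviscid}
Let $\gamma\ge1$ and $0<\eta<1/2$. There exist $u_*,T>0$ and a datum $U_0=(v_0,u_0)$, smooth on $\bbr\setminus\{0\}$, with
\beq\label{datum}
|v_0(x)-1|+|u_0(x)+u_*\,\mathrm{sgn}\,x|\le\eta\,\mathbf 1_{\{|x|\le2\}},
\eeq
for which \eqref{Euler} has a family $\{U^a\}_{a\in[-1,1]}$ of entropy solutions on $[0,T]$ with the following properties.\\
(i) If $a\ne a'$, then $U^a$ and $U^{a'}$ differ on $(0,T')\times\bbr$ for every $T'\in(0,T]$.\\
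(ii) For every smooth positive viscosity coefficient $\mu$, every $U^a$ is an inviscid limit with datum $U_0$.\\
In particular, entropy solutions of \eqref{Euler} are not unique in the class of inviscid limits from \eqref{NS}.
\end{theorem}

\begin{remark}
1. The datum is a uniformly small perturbation of the Riemann datum for two colliding streams. The speed $u_*$ is large and depends on $\eta$. After a dilation of $(t,x)$, the perturbation is also arbitrarily small in $L^1\cap L^2$, with $u_*$ unchanged. Thus stability of a given solution, as studied in \cite{KV,KV2}, has to be distinguished from uniqueness for nearby data.\\
2. The solutions stay away from vacuum, so the theorem carries over to Eulerian coordinates. It covers isothermal gases ($\gamma=1$) and the shallow water equations ($\gamma=2$).\\
3. As in \cite{KV,CKV}, the Navier-Stokes data depend on $\nu$. By interlacing the families for different $a$, one gets well-prepared data whose solutions have no limit as $\nu\to0$. We do not decide whether the solutions of \eqref{NS} with the datum $U_0$ itself converge.
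\end{remark}

The heart of the matter is the construction of the solutions $U^a$ at the level of the Euler system.

\begin{theorem}\label{thm_euler}
Let $\gamma\ge1$ and $0<\eta<1/2$. There exist $u_*,T>0$, a datum $U_0$ as in \eqref{datum} with $|\partial_xU_0|\le C/|x|$, and weak solutions $U^a\in C([0,T];U_0+L^1(\bbr))$ of \eqref{Euler} with $U^a(0)=U_0$, $a\in[-1,1]$, such that Theorem \ref{thm_inviscid} (i) and the following hold.\\
(a) The $U^a$ take their values in one compact subset of $(0,\infty)\times\bbr$, and are constant for large $|x|$.\\
(b) For $t>0$, $U^a$ is piecewise $C^6$ with exactly two Lax shocks $x=\pm X^a(t)$, and its total variation is at most $C(1+\log(T/t))$.
\end{theorem}

\begin{remark}
1. The datum misses $BV$ only by a logarithm. It belongs to $H^s_{\rm loc}$ for all $s<1/2$. Hence the uniqueness theorems of \cite{BMV,CFK} do not extend to large amplitudes.\\
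2. The $BV$ functions $U^a(t)$ converge to $U_0$ in $L^1$ as $t\to0$, for every $a$. Hence no $L^1$-continuous semigroup on bounded data away from vacuum can contain all piecewise smooth solutions of \eqref{Euler}.
\end{remark}

Section \ref{sec:idea} describes the strategy. Section \ref{sec:pre} introduces characteristic coordinates and potentials. Theorem \ref{thm_euler} is proved in Section \ref{sec:euler}, and Theorem \ref{thm_inviscid} in Section \ref{sec:main}. The appendix contains a linear estimate.

\section{Ideas of the proof}\label{sec:idea}

\noindent{\bf Non-uniqueness from instability.}
We construct a solution $\bar U$ which is invariant under one dilation $(t,x)\mapsto(\Lambda t,\Lambda x)$, and a linear perturbation of size $t^\beta$ with $\beta>0$. This perturbation vanishes at $t=0$, so it can be completed to new solutions with the same datum. This is the scheme proposed by Jia-\v Sver\'ak \cite{JS} for incompressible flows, and used in \cite{Vi,ABC} with a force. Here there is no force. The energy that feeds the instability comes from the gas entering the shocks.

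\vskip0.3cm
\noindent{\bf The Euler solutions: Theorem \ref{thm_euler}.}

{\it Step 1: An acoustic cavity.} Two fast streams collide and form a layer of dense gas, bounded by two shocks. We take the speed of the shocks in the mass variable to be of order $\delta\ll1$, relative to the sound speed in the layer. Sound then crosses the layer about $1/\delta$ times while the mass of the layer doubles, and each reflection loses a fraction $O(\delta)$. By symmetry, half of the layer behaves like a tube with one closed end and one open end. Nonlinear resonance in such tubes is a classical subject \cite{SM}.

{\it Step 2: A standing wave.} A faint modulation of the incoming density, periodic in $\log|x|$, sustains a standing wave of amplitude $\eps$ in the layer. We build the wave first and read off the incoming gas afterwards. We prescribe periodic data on the axis of symmetry and evolve in space, as Temple and Young do in \cite{TY}. The main point is that the shock can be made a straight line in characteristic coordinates. This is an underdetermined problem, and it is solved without small divisors (Lemma \ref{lem:inner}). As a result, linear waves are not focused by repeated reflections.

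{\it Step 3: Parametric resonance.} In these coordinates the linearized system is a wave equation with a potential proportional to $\eps^2(\cos2y-\cos2\tau)$, up to smaller terms. The coefficient is nonzero for every $\gamma\ge1$. If the width of the layer is tuned correctly, the fundamental mode behaves like an unstable solution of Mathieu's equation, with growth rate of order $\eps^2$ (Proposition \ref{prop:main}). We choose $\delta=\eps^3$, so this growth beats both the damping and the expansion of the layer.

{\it Step 4: The nonlinear problem.} Following Grenier \cite{Gr}, we expand to high order in $t^\beta$. A crude estimate then removes the error.

\vskip0.3cm
\noindent{\bf The inviscid limit: Theorem \ref{thm_inviscid}.}
On each interval $[t_0,T]$ with $t_0>0$, the solution $U^a$ has two shocks that do not interact. Viscous limits toward solutions of this kind go back to Goodman-Xin \cite{GX}; see \cite{GMWZ} for physical viscosity under a spectral condition. We need two large shocks and a general $\mu$, so we give a direct proof. It uses the antiderivative method \cite{Go} in the effective velocity \cite{BD}, which is known to handle viscous shocks of any amplitude \cite{VY,HH}. We then let $t_0\to0$ slowly as $\nu\to0$.

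\section{Preliminaries}\label{sec:pre}

\subsection{Riemann invariants}
In Sections \ref{sec:pre} and \ref{sec:euler} we rescale $t$ and $u$ so that $p(v)=v^{-\gamma}/\gamma$. For every $K>0$, the system \eqref{Euler} is invariant under
\beq\label{scaling}
(t,x,v,u)\mapsto\big(K^{\frac{\gamma+1}2}t,\ x,\ Kv,\ K^{\frac{1-\gamma}2}u\big).
\eeq
We set
\[
c(v):=\sqrt{-p'(v)}=v^{-\frac{\gamma+1}2},\qquad q(v):=\int_v^1c(v')\,dv',\qquad w_\pm:=q(v)\pm u.
\]
For smooth solutions, \eqref{Euler} is equivalent to $(\partial_t\pm c\,\partial_x)w_\pm=0$. We regard $v$, $n:=1/c$ and $N:=\sqrt n=v^{(\gamma+1)/4}$ as analytic functions of $q$ near $0$. Since $dv/dq=-n$, we have $N(0)=1$ and
\beq\label{N12}
N_1:=N'(0)=-\frac{\gamma+1}4\ne0,\qquad N_2:=N''(0)=\frac{(\gamma+1)(3\gamma-1)}{16}>0.
\eeq

\subsection{Characteristic coordinates}
Let $f$ be a small smooth function on $\bbt:=\bbr/2\pi\mathbb Z$. On the strip $(\tau,y)\in\bbr\times[0,2]$ we define
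\[
w_\pm:=f(\tau\mp y),\qquad q=\tfrac12(w_++w_-),\qquad u=\tfrac12(w_+-w_-).
\]
Then $u=q_y=0$ on $y=0$. With $D_\pm:=\partial_\tau\pm\partial_y$, we consider the linear system
\beq\label{lin}
V_\tau=nH_y,\quad V_y=nH_\tau,\qquad\mbox{that is,}\qquad D_\pm V=\pm nD_\pm H.
\eeq
It governs both the change of variables and the linearized Euler system.

\begin{lemma}\label{lem:char}
1) The pair $(V,H)$ solves \eqref{lin} if and only if $\phi_\pm:=NH\mp V/N$ solve
\beq\label{phi}
D_\pm\phi_\pm=(D_\pm\log N)\,\phi_\mp.
\eeq
2) If $(V,H)$ solves \eqref{lin}, then $\psi:=NH$ solves
\beq\label{wave}
\psi_{\tau\tau}-\psi_{yy}=\mathcal W\psi,\qquad\mathcal W:=\frac{N''(q)}{N(q)}f'(\tau-y)f'(\tau+y).
\eeq
Conversely, if $\psi$ solves \eqref{wave} and $e^{-\kappa\tau}\psi$ is periodic in $\tau$ for some $\kappa>0$, then $H:=\psi/N$ and $V:=\int_{-\infty}^\tau nH_y\,d\tau'$ solve \eqref{lin}.\\
3) Suppose that a solution of \eqref{lin}, denoted by $(t,x)$, is a diffeomorphism onto its image. Then $w_\pm$, as functions of $(t,x)$, define a solution of \eqref{Euler}. Moreover, $(V,H)$ solves \eqref{lin} if and only if
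\beq\label{linE}
V_t=H_x,\qquad H_t=c^2V_x.
\eeq
\end{lemma}
\begin{proof}
Part 1) follows from
\[
D_\pm\phi_\pm=(D_\pm\log N)\phi_\mp\mp N^{-1}(D_\pm V\mp nD_\pm H).
\]
For 2), the compatibility condition for \eqref{lin} is $(nH_\tau)_\tau=(nH_y)_y$. This reads $N(\psi_{\tau\tau}-\psi_{yy})=(N_{\tau\tau}-N_{yy})\psi$. Since $D_+D_-q=0$, we have
\[
N_{\tau\tau}-N_{yy}=N''(q)\,D_+q\,D_-q=N''(q)f'(\tau+y)f'(\tau-y).
\]
For 3), the system \eqref{lin} for $(t,x)$ gives $D_\pm=(D_\pm t)(\partial_t\pm c\,\partial_x)$ with $D_\pm t\ne0$. Hence $D_\pm w_\pm=0$ is the Euler system. Likewise \eqref{lin} becomes $(\partial_t\pm c\,\partial_x)V=\pm n(\partial_t\pm c\,\partial_x)H$, which is \eqref{linE}.
\end{proof}

We solve \eqref{wave} with $y$ as the evolution variable. For $\kappa\ge0$ and a function $g$ on $\bbt$, let
\[
C_\kappa(y)g(\tau):=\tfrac12\big(e^{\kappa y}g(\tau+y)+e^{-\kappa y}g(\tau-y)\big),\qquad S_\kappa(y):=\int_0^yC_\kappa(y')\,dy'.
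\]
The operator $S_\kappa(y)$ gains one derivative. The solution $\psi=e^{\kappa\tau}\hat\psi$ of \eqref{wave} with $\hat\psi=g_0$ and $\hat\psi_y=g_1$ on $y=0$ is given by the Volterra equation
\beq\label{duh}
\hat\psi(y)=C_\kappa(y)g_0+S_\kappa(y)g_1-\int_0^yS_\kappa(y-y')\big(\mathcal W\hat\psi\big)(y')\,dy'.
\eeq

\subsection{Potentials}
Let $F(U):=(-u,p(v))$. A solution of \eqref{Euler} has a potential $\Psi=(Y,\Pi)$ with
\beq\label{pot}
\Psi_x=U,\qquad\Psi_t+F(\Psi_x)=0.
\eeq
The first two conditions in \eqref{RH} say that the jump of $\Psi$ is constant along the shock, so $\Psi$ can be taken continuous. The linearization of \eqref{pot} is \eqref{linE}.

Suppose that the solution to the right of a shock is kept fixed, and that the shock is moved by $X_1(t)$. To first order, continuity of $\Psi$ forces the perturbation on the left to satisfy $(V,H)=X_1[U]$. Since $[U]=[v](1,-\sigma)$, this amounts to
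\beq\label{bc}
H+\sigma V=0\quad\mbox{on the shock}.
\eeq

\section{Proof of Theorem \ref{thm_euler}}\label{sec:euler}

All our solutions have $v$ even and $u$ odd in $x$. We therefore work in $x\ge0$, with $u=0$ on $x=0$. For small $\eps>0$ we set
\beq\label{param}
\Delta:=\frac{\pi N_2}{16},\qquad\ell:=\frac\pi2-\Delta\eps^2,\qquad\delta:=\eps^3,\qquad\Lambda:=e^{2\pi\delta}.
\eeq
Constants are independent of $\eps$, except in Section \ref{sec:nonlin}, where $\eps$ is fixed.

\subsection{Construction of the reference solution}
Given a left state $(v,u)$ near $(1,0)$ and a parameter $b$ near $\pi/2$, we look for a shock of the form
\beq\label{ansatz}
\sigma=\delta\hat\sigma,\qquad v^\up=\frac\omega{\delta^2},\qquad u^\up=-\frac1{\gamma b\delta}+\delta^{\gamma-1}q(\omega),
\eeq
where $U^\up$ is the right (upstream) state. Since $q(\omega/\delta^2)=q(\delta^{-2})+\delta^{\gamma-1}q(\omega)$, all these right states have the same $w_-$ when $b$ is fixed. The first two conditions in \eqref{RH} become
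\[
\hat\sigma(\omega-\delta^2v)=\frac1{\gamma b}+\delta u-\delta^\gamma q(\omega),\qquad
\hat\sigma^2(\omega-\delta^2v)=p(v)-\delta^{2\gamma}p(\omega).
\]
We apply the implicit function theorem, treating $\delta$ and $\delta^\gamma$ as two small parameters. It gives
\beq\label{sigom}
\hat\sigma(v,u,b)=b\,v^{-\gamma}+O(\delta),\qquad\omega(v,u,b)=\frac{v^\gamma}{\gamma b^2}+O(\delta).
\eeq
These functions are analytic, and \eqref{sigom} holds, on a fixed complex neighborhood of $(1,0,\pi/2)$. The third condition in \eqref{RH} is clear.

\begin{lemma}\label{lem:inner}
For small $\eps$, there exist $b=\pi/2+O(\eps)$, a smooth function $f$ on $\bbt$ with
\beq\label{f}
\|f-\eps\cos\tau\|_{C^1}\le C\eps^2,
\eeq
and a smooth solution $(t,x)$ of \eqref{lin} on $\bbr\times[0,2]$ such that:\\
1) $(t,x)(\tau+2\pi,y)=\Lambda\,(t,x)(\tau,y)$, and $x=0$ on $y=0$;\\
2) $e^{-\delta\tau}(t_\tau,x_y,x_\tau)=(1,1,0)+O(\eps)$;\\
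3) $x_\tau=\delta\,\hat\sigma(v,u,b)\,t_\tau$ on $y=\ell$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the Banach algebra of real functions $g=\sum g_ke^{ik\tau}$ with norm $\|g\|:=\sum e^{|k|}|g_k|$. Translations are isometries of $\mathcal A$. Consider $f$ of mean zero and $m$, with
\[
\|f'\|+\|m-1\|\le\varrho\ll1.
\]
Let $\hat\psi$ solve \eqref{duh} with $\kappa=\delta$, $g_0=0$ and $g_1=m$. Put $\hat x:=\hat\psi/N$ and $x:=e^{\delta\tau}\hat x$, and define $t$ by Lemma \ref{lem:char} 2). Then 1) holds.

We have $\|\mathcal W\|\le C\varrho^2$, and $S_\delta$ gains a derivative. Therefore $\hat x$, $\hat x_\tau$ and $\hat x_y$ are bounded in $\mathcal A$ and analytic in $(f',m)$, uniformly in $y$ and $\eps$. Since $q=C_0(y)f$,
\beq\label{xexp}
\hat x=y+S_0(y)(m-1)-N_1\,y\,C_0(y)f+O(\delta+\varrho^2).
\eeq
This expansion may be differentiated once in $\tau$ or $y$. The remainders have Lipschitz constant $O(\delta+\varrho)$ with respect to $(f',m)$.

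As $t_\tau=nx_y$, condition 3) reads
\beq\label{cond}
\hat x_\tau(\cdot,\ell)=\delta\,\mathcal G,\qquad\mathcal G:=\big(\hat\sigma\,n\,\hat x_y-\hat x\big)(\cdot,\ell)=b-\ell+O(\delta+\varrho).
\eeq
By the implicit function theorem, there is a Lipschitz function $b=b(f',m)=\ell+O(\delta+\varrho)$ for which $\mathcal G$ has mean zero. We make this choice. Let
\[
\mathbf c\,g:=\tfrac12\big(g(\cdot+\ell)+g(\cdot-\ell)\big),\qquad\mathbf s\,g:=\tfrac12\big(g(\cdot+\ell)-g(\cdot-\ell)\big).
\]
By \eqref{xexp}, equation \eqref{cond} takes the form
\beq\label{cond2}
\mathbf s\,(m-1)-\ell N_1\,\mathbf c\,f'+\mathcal R(f',m)=0.
\eeq
Here $\mathcal R$ has mean zero, norm $O(\delta+\varrho^2)$, and Lipschitz constant $O(\delta+\varrho)$.

Neither $\mathbf s$ nor $\mathbf c$ need have a bounded inverse, but $\mathbf c^2-\mathbf s^2=I$. We thus look for
\[
f'=-\eps\sin\tau-\frac1{\ell N_1}\mathbf c\,g,\qquad m=1-\mathbf s\,g,
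\]
with $g\in\mathcal A$ of mean zero. Then \eqref{cond2} becomes
\[
g=-\eps\,\ell N_1\cos\ell\,\sin\tau-\mathcal R(f',m).
\]
For $\|g\|\le\eps$ we may take $\varrho=O(\eps)$. The right-hand side then has norm $O(\eps^2)$ and Lipschitz constant $O(\eps)$. So there is a fixed point, and $\|g\|\le C\eps^2$. This gives \eqref{f} and 3), while 2) follows from \eqref{xexp} and $t_\tau=nx_y$. The solution is analytic in $\tau$, hence smooth in $(\tau,y)$ by \eqref{wave}.
\end{proof}

By 2), we have $t=\delta^{-1}e^{\delta\tau}(1+O(\eps))$, and the Jacobian $n(x_y^2-x_\tau^2)$ is positive. For fixed $y$, the map $\tau\mapsto t$ is an increasing bijection onto $(0,\infty)$. For fixed $t$, $x$ increases with $y$. Hence $(t,x)$ is a diffeomorphism of the strip onto a wedge $\Omega$ with vertex at the origin.

By Lemma \ref{lem:char}, we obtain a smooth solution $\bar U$ of \eqref{Euler} on $\Omega$, with $\bar U(\Lambda t,\Lambda x)=\bar U(t,x)$. The line $y=\ell$ is mapped to a curve $x=\bar X(t)$ in the interior of $\Omega$, with speed $\sigma=\delta\hat\sigma$. It remains to construct the gas ahead of this curve.

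\begin{lemma}\label{lem:outer}
There is a smooth solution $U^\up$ of \eqref{Euler} on a neighborhood of $\{t\ge0,\ x\ge\bar X(t)\}\setminus\{(0,0)\}$ in $\{t\ge0\}$, invariant under the dilation by $\Lambda$, which is joined to $\bar U$ by a Lax shock along $\bar X$. It has constant $w_-$, and for some $v_*\sim\delta^{-2}$ and $u_*>0$,
\beq\label{upsize}
|v^\up/v_*-1|\le C\eps^2,\qquad|u^\up+u_*|\le C\delta^{\gamma-1}\eps^2.
\eeq
\end{lemma}
\begin{proof}
Since $\cos\ell=O(\eps^2)$, \eqref{f} gives $q(\cdot,\ell)=\mathbf c\,f=O(\eps^2)$ in $C^1$. By \eqref{sigom}, along $y=\ell$ we have $\omega=1/(\gamma b^2)+O(\eps^2)$ in $C^1$. Thus \eqref{ansatz} defines a periodic state $U^\up(\tau)$ which satisfies \eqref{upsize} and has constant $w_-$. Its sound speed satisfies
\[
c^\up=O(\delta^{\gamma+1}),\qquad\partial_\tau c^\up=O(\delta^{\gamma+1}\eps^2).
\]
Write $(t_\ell,x_\ell)(\tau):=(t,x)(\tau,\ell)$. We assign the value $U^\up(\tau)$ to the segment
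\[
x=x_\ell(\tau)+c^\up(\tau)\big(t-t_\ell(\tau)\big),\qquad0\le t\le2t_\ell(\tau).
\]
At fixed $t$, since $\gamma\ge1$,
\[
\partial_\tau x=(\sigma-c^\up)\,t_\ell'+(\partial_\tau c^\up)(t-t_\ell)=\delta e^{\delta\tau}\big(\pi/2+O(\eps)\big)>0.
\]
So the segments are disjoint and cover the stated neighborhood. Along them $w_+$ is constant, and they define a smooth simple wave.
\end{proof}

Let $\bar\Psi$ and $\Psi^\up$ be the potentials of $\bar U$ and $U^\up$ which vanish at the origin. They agree on $x=\bar X(t)$, and $\bar Y=0$ on $x=0$.

\subsection{The linearized problem}
We say that a smooth function $\varphi$ has \emph{degree} $\alpha$ if
\[
\varphi(\Lambda t,\Lambda x)=\Lambda^\alpha\varphi(t,x).
\]
On $\Omega$, this means that $e^{-\alpha\delta\tau}\varphi$ is periodic in $\tau$. Such a function is $O(t^\alpha)$ on $\Omega$, together with all its derivatives in $t\partial_t$ and $t\partial_x$. The functions $\bar\Psi$, $\Psi^\up$ and $\bar X$ have degree $1$.

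For $\kappa>0$ and $g\in L^2(\bbt)$, let $(V,H)$ be the solution of \eqref{lin} with
\[
V=0,\qquad NH=e^{\kappa\tau}g\qquad\mbox{on }y=0.
\]
It is obtained by integrating \eqref{phi} along characteristics, starting from $y=0$. It equals $e^{\kappa\tau}$ times a periodic function. In view of \eqref{bc}, we define
\beq\label{L}
\mathcal L_\kappa g:=e^{-\kappa\tau}N(H+\sigma V)\big|_{y=\ell}=\tfrac12e^{-\kappa\tau}\big((1+n\sigma)\phi_-+(1-n\sigma)\phi_+\big)\big|_{y=\ell},
\eeq
and
\[
\Sigma:=\{\kappa>0:\ \ker\mathcal L_\kappa\ne\{0\}\}.
\]

\begin{lemma}\label{lem:fred}
1) The operator $\mathcal L_\kappa$ is Fredholm of index zero on $L^2(\bbt)$. If $\mathcal L_\kappa g$ is smooth, so is $g$.\\
2) The set $\Sigma$ is bounded.\\
3) Let $\alpha>0$ with $\alpha\delta\notin\Sigma$. For every $R$ of degree $\alpha-1$ on $\Omega$, and every $B(t)$ of degree $\alpha$, there is a solution of degree $\alpha$ to
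\beq\label{inhom}
\left\{\begin{array}{l}
V_t=H_x,\quad H_t-c^2V_x=R\quad\mbox{in }\Omega,\\
V=0\ \mbox{ on }x=0,\qquad H+\sigma V=B\ \mbox{ on }x=\bar X(t).
\end{array}\right.
\eeq
\end{lemma}
\begin{proof}
1) Let $\phi_\pm^0:=e^{\kappa(\tau\mp y)}g(\tau\mp y)$. The integral of $(D_\pm\log N)\phi^0_\mp$ along a $D_\pm$-characteristic is an integral in $y'$ of $g(\tau\mp y\pm2y')$ against a smooth kernel. It therefore gains one derivative. By Gronwall's inequality in $y$, so does $\phi_\pm-\phi_\pm^0$. Hence
\[
\mathcal L_\kappa g=\tfrac12(1+n\sigma)e^{\kappa\ell}\Big(g(\cdot+\ell)+\frac{1-n\sigma}{1+n\sigma}e^{-2\kappa\ell}g(\cdot-\ell)\Big)+\mathcal Qg,
\]
where $\mathcal Q$ maps $H^k(\bbt)$ to $H^{k+1}(\bbt)$ for all $k\ge0$. The coefficient of $g(\cdot-\ell)$ inside the parentheses has supremum less than $1$. So the first part is invertible on every $H^k$ by a Neumann series; derivatives only introduce polynomial factors in this series. This proves 1).

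2) For a nonzero element of the kernel, \eqref{L} gives $|\phi_-|\le|\phi_+|$ on $y=\ell$, and $\phi_+=\phi_-$ on $y=0$. By \eqref{phi}, the function $\mathcal E(\tau):=\int_0^\ell(\phi_+^2+\phi_-^2)\,dy$ satisfies $\mathcal E'\le C\mathcal E$. But $\mathcal E(\tau+2\pi)=e^{4\pi\kappa}\mathcal E(\tau)$ and $\mathcal E\not\equiv0$. Hence $2\kappa\le C$.

3) The source $R$ adds terms of degree $\alpha$ to \eqref{phi}. We first solve the resulting system with zero data on $y=0$. We then correct the condition on $y=\ell$ by a homogeneous solution, using that $\mathcal L_{\alpha\delta}$ is invertible by 1).
\end{proof}

\subsection{Main proposition}
The following proposition contains the instability.

\begin{proposition}\label{prop:main}
For all sufficiently small $\eps$, there exists $\kappa\in\Sigma$ with
\[
\tfrac12\Delta\eps^2\le\kappa\ell\le2\Delta\eps^2.
\]
In particular, $\sup\Sigma>\delta$.
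\end{proposition}

\subsection{Proof of Theorem \ref{thm_euler} from Proposition \ref{prop:main}}\label{sec:nonlin}
Fix a small $\eps$. Since $\delta<\sup\Sigma<\infty$, we can choose $\kappa\in\Sigma$ with $2\kappa-\delta>\sup\Sigma$. Set $\beta:=\kappa/\delta-1$. Then
\beq\label{nonres}
\beta>0,\qquad(1+\beta)\delta\in\Sigma,\qquad(1+j\beta)\delta\notin\Sigma\quad\mbox{for all }j\ge2.
\eeq
All estimates below are uniform in $a\in[-1,1]$.

\vskip0.2cm
\noindent{\it Step 1: Approximate solutions.}
We keep $U^\up$ fixed and seek
\[
\Psi^\app=\bar\Psi+\sum_{j=1}^Ja^j\Psi_j,\qquad X^\app=\bar X+\sum_{j=1}^Ja^jX_j,
\]
where $\Psi_j=(V_j,H_j)$ and $X_j$ have degree $1+j\beta$. We substitute these sums into \eqref{pot}, into $Y(t,0)=0$, and into
\beq\label{match}
\Psi(t,X(t))=\Psi^\up(t,X(t)).
\eeq
Taylor expansion in $a$ gives, at order $j$, the equations
\[
\partial_tV_j=\partial_xH_j,\qquad\partial_tH_j-c^2\partial_xV_j=R_j,\qquad V_j(t,0)=0,
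\]
together with
\[
\Psi_j(t,\bar X)-X_j[v](1,-\sigma)=B_j.
\]
Here $R_j$ and $B_j$ depend only on the previous terms. They have degrees $j\beta$ and $1+j\beta$ respectively, and $R_1=0$, $B_1=0$. Eliminating $X_j$ leads to \eqref{inhom}.

For $j=1$, we take the smooth real solution given by a nonzero element of $\ker\mathcal L_\kappa$. For $j\ge2$, we use \eqref{nonres} and Lemma \ref{lem:fred}. We note that
\beq\label{nontriv}
\partial_x\Psi_1\not\equiv0\quad\mbox{in }\{0<x<\bar X(t)\}.
\eeq
Indeed, otherwise \eqref{linE} would make $\Psi_1$ constant there, hence zero by its degree. But $H_1\not\equiv0$ on $x=0$.

For small $t$, the region $0\le x\le X^\app(t)$ lies in $\Omega$. The function $U^\app:=\partial_x\Psi^\app$ satisfies $u^\app(t,0)=0$. It solves \eqref{Euler}, multiplied by $t$, up to an error $O(t^{(J+1)\beta})$. Differentiating \eqref{match} in $t$ shows that the Rankine-Hugoniot conditions hold up to an error of the same order. The same bounds hold after applying $t\partial_t$ and $t\partial_x$ any number of times.

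\vskip0.2cm
\noindent{\it Step 2: Exact solutions.}
We fix the domain by setting
\[
\theta:=\log t,\qquad z:=x/X(t)\in[0,1],\qquad\zeta:=X(t)/t,\qquad Z:=(w_+,w_-,\zeta).
\]
The reference solution $\bar Z$ is smooth and periodic in $\theta$.

Near the reference solution, the Rankine-Hugoniot conditions with right state $U^\up(t,t\zeta)$ can be solved for $w_-$ and $\sigma$. Indeed, the derivatives of $(\sigma[v]+[u],\,[p]-\sigma[u])$ with respect to $\sigma$ and $w_-$ are $[v](1,\sigma)$ and $\frac12(1+n\sigma)(1,-c)$, which are independent. We write the solution as $w_-=\mathcal B[Z]$ and $\sigma=\mathcal S[Z]$. Here $\mathcal B[Z]$ and $\mathcal S[Z]$ are smooth functions of $(\theta,\zeta(\theta),w_+(\theta,1))$, periodic in their first argument. The problem becomes
\beq\label{fixed}
\left\{\begin{array}{l}
\partial_\theta w_\pm+\lambda_\pm[Z]\,\partial_zw_\pm=0,\qquad\zeta'=\mathcal S[Z]-\zeta,\\
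w_+=w_-\ \mbox{ on }z=0,\qquad w_-=\mathcal B[Z]\ \mbox{ on }z=1,
\end{array}\right.
\eeq
where $\lambda_\pm[Z]:=(\pm c(v)-z\mathcal S[Z])/\zeta$. Since $\sigma<c$, the speeds $\pm\lambda_\pm$ are bounded below near $\bar Z$.

By Step 1, $Z^\app-\bar Z=O(e^{\beta\theta})$, and $Z^\app$ solves \eqref{fixed} with residuals $O(e^{(J+1)\beta\theta})$. Both bounds hold with all derivatives, and there is no residual on $z=0$.

Put $Z=Z^\app+d$ with $d=(d_+,d_-,d_0)$. Then \eqref{fixed} reads
\beq\label{diff}
\left\{\begin{array}{l}
(\partial_\theta+\lambda_\pm[Z]\,\partial_z)d_\pm=F_\pm[d],\qquad d_0'=F_0[d],\\
d_+=d_-\ \mbox{ on }z=0,\qquad d_-=Bd_++B_0d_0+G[d]\ \mbox{ on }z=1.
\end{array}\right.
\eeq
The coefficients $B$ and $B_0$ are the derivatives of $\mathcal B$ in $w_+$ and $\zeta$ at $Z^\app$. Up to the residuals,
\[
F_\pm[d]=\big(\lambda_\pm[Z^\app]-\lambda_\pm[Z]\big)\partial_zw_\pm^\app,\qquad F_0[d]=\mathcal S[Z]-\mathcal S[Z^\app]-d_0,
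\]
and $G[d]$ is the quadratic Taylor remainder of $\mathcal B$. We use the norms
\beq\label{norm}
\|d\|_k:=\sum_{i=0}^k\rho^{-i}\sup_{\theta\le\theta_0}e^{-\rho\theta}|\nabla^id|.
\eeq
We choose first $\rho\ge\max(1,2\beta)$ large, then $J$ with $(J+1)\beta>\rho$, and finally $\theta_0$ very negative. Below, $o(1)$ refers to $\theta_0\to-\infty$.

On the ball $\|d\|_7\le1$, we have $Z-\bar Z=o(1)$ in $W^{7,\infty}$, and $Z^\app-\bar Z=o(1)$ in $C^8$. So for $d,d'$ in this ball,
\[
\|F[d]\|_7\le C,\qquad\|G[d]\|_7=o(1),
\]
\[
\|F[d]-F[d']\|_0\le C\|d-d'\|_0,\qquad\|G[d]-G[d']\|_0\le o(1)\|d-d'\|_0,
\]
where $F=(F_+,F_-,F_0)$, and $C$ is independent of $\rho$ and $J$.

Given $d$ in the ball, define $\tilde d$ as follows. First, $\tilde d_0:=\int_{-\infty}^\theta F_0[d]$. Next, $\tilde d_\pm$ solve the linear problem obtained from \eqref{diff} by freezing $\lambda_\pm[Z]$, $F_\pm[d]$ and $G[d]$, and using $B_0\tilde d_0$ in the boundary condition. Lemma \ref{lem:linear} gives
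\[
\|\tilde d\|_7\le C\rho^{-1}+o(1),\qquad\|\tilde d-\tilde d'\|_0\le\big(C\rho^{-1}+o(1)\big)\|d-d'\|_0.
\]
In the second bound, the extra source $(\lambda_\pm[Z']-\lambda_\pm[Z])\partial_z\tilde d'_\pm$ is part of the $o(1)$ term. The ball is complete for $\|\cdot\|_0$. Hence $d\mapsto\tilde d$ has a fixed point, which belongs to $W^{7,\infty}\subset C^6$.

\vskip0.2cm
\noindent{\it Step 3: Conclusion.}
We have found, for $0<t\le e^{\theta_0}$, a $C^6$ solution $U^a$ on $0\le x\le X^a(t)$, joined to $U^\up$ by a Lax shock. We set $U^a=U^\up$ for $x>X^a(t)$, and reflect about $x=0$.

The extension is $C^6$ across $x=0$. Indeed, this line is non-characteristic, so the equations determine all $x$-derivatives from the trace, and the solution and its mirror image have the same trace. Since $X^a(t)=O(t)$, every $U^a$ is a weak solution with datum $U^\up(0,\cdot)$ on $x>0$.

Because $\rho\ge2\beta$, at any point $(t,x)$ with $0<x<\bar X(t)$ we have, as $m\to\infty$,
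\[
\big(U^a-U^{a'}\big)(\Lambda^{-m}t,\Lambda^{-m}x)=(a-a')\Lambda^{-m\beta}\,\partial_x\Psi_1(t,x)+O(\Lambda^{-2m\beta}).
\]
Together with \eqref{nontriv}, this proves property (i) of Theorem \ref{thm_inviscid}.

Next, we modify the datum smoothly for $x\ge1$ so that it equals $(v_*,-u_*)$ for $x\ge2$, keeping $w_-$ constant and \eqref{upsize} valid. We replace $U^\up$ by the corresponding simple wave. For small $T$, this wave is smooth in $\{t\le T,\ x\ge1/2\}$ and unchanged for $x\le1$, while $X^a(T)<1/2$. The derivative $\partial_xU^a$ is $O(1/t)$ between the shocks and $O(1/|x|)$ outside. This gives (a) and (b).

Finally, we apply \eqref{scaling} with $K=1/v_*$, which multiplies velocities by $O(\delta^{1-\gamma})$, and we undo the normalization of $p$. By \eqref{upsize}, we obtain \eqref{datum} with $\eta=O(\eps^2)$. \qed

\subsection{Proof of Proposition \ref{prop:main}}
Write $\kappa\ell=s\eps^2$ with $s\in[\Delta/2,2\Delta]$. All operator norms are taken on $L^2(\bbt)$, and all limits as $\eps\to0$ are uniform in $s$. Let $e_k:=e^{ik\tau}$.

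\vskip0.2cm
\noindent{\it Step 1: Expansion of $\mathcal L_\kappa$.}
By \eqref{wave} and \eqref{f},
\[
\mathcal W=\eps^2N_2\sin(\tau-y)\sin(\tau+y)+O(\eps^3)=\frac{\eps^2N_2}2(\cos2y-\cos2\tau)+O(\eps^3).
\]
On $y=0$, we have $H_y=V_\tau/n=0$ and $N_y=0$. Thus $e^{-\kappa\tau}NH$ solves \eqref{duh} with $g_0=g$ and $g_1=0$. By \eqref{phi}, $e^{-\kappa\tau}V$ is bounded in $L^2(\bbt)$ by $C\|g\|_{L^2}$, and $\sigma=O(\eps^3)$. Moreover,
\[
\|C_\kappa(y)-C_0(y)\|+\|S_\kappa(\ell-y)-S_0(\tfrac\pi2-y)\|\le C\eps^2.
\]
Therefore
\beq\label{Lexp}
\mathcal L_\kappa=C_\kappa(\ell)+\eps^2\mathcal K+O(\eps^3),
\eeq
where
\[
\mathcal Kg:=\frac{N_2}2\int_0^{\pi/2}S_0(\tfrac\pi2-y)\big[(\cos2\tau-\cos2y)\,C_0(y)g\big]\,dy.
\]
The operator $\mathcal K$ gains a derivative, so it is compact.

\vskip0.2cm
\noindent{\it Step 2: Computation of $\mathcal K$.}
The operator $\mathcal K$ preserves the parity of the Fourier index. Let $j,k$ be odd. Then
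\[
C_0(y)e_k=\cos(ky)\,e_k,\qquad S_0(\tfrac\pi2-y)e_j=\frac{\sin(j\pi/2)}j\cos(jy)\,e_j,
\]
and
\[
\int_0^{\pi/2}\cos jy\cos ky\,dy=\frac\pi4\mathbf 1_{\{|j|=|k|\}},\qquad\int_0^{\pi/2}\cos^2ky\,\cos2y\,dy=\frac\pi8\mathbf 1_{\{|k|=1\}}.
\]
Since $\cos2\tau\,e_k=\frac12(e_{k+2}+e_{k-2})$, we find $\mathcal Ke_k=0$ for odd $|k|\ge3$, and $\mathcal Ke_{\pm1}=\Delta(e_{\mp1}-e_{\pm1})$. That is,
\beq\label{K}
\mathcal K\cos\tau=0,\qquad\mathcal K\sin\tau=-2\Delta\sin\tau.
\eeq

\vskip0.2cm
\noindent{\it Step 3: Reduction to rank one.}
The operator $C_\kappa(\ell)$ is the Fourier multiplier with symbol
\[
\cosh((\kappa+ik)\ell)=\cosh\kappa\ell\,\cos k\ell+i\sinh\kappa\ell\,\sin k\ell.
\]
This symbol has modulus at least $\sinh\kappa\ell\ge\Delta\eps^2/2$. Hence $\eps^2C_\kappa(\ell)^{-1}$ is uniformly bounded. For fixed $k$, its symbol converges to
\[
0\quad\mbox{if $k$ is even},\qquad\big(\sin(k\pi/2)\,(k\Delta+is)\big)^{-1}\quad\mbox{if $k$ is odd}.
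\]
So $\eps^2C_\kappa(\ell)^{-1}$ converges strongly to a multiplier $M(s)$. On the span of $\cos\tau$ and $\sin\tau$, we have $M(s)=(\Delta+s\partial_\tau)^{-1}$. Since $\mathcal K$ is compact, \eqref{Lexp} gives
\[
A_\eps(s):=C_\kappa(\ell)^{-1}\mathcal L_\kappa-I\ \longrightarrow\ A_0(s):=M(s)\mathcal K\qquad\mbox{in operator norm}.
\]

By Step 2, $A_0(s)$ annihilates all even modes, all odd modes with $|k|\ge3$, and $\cos\tau$. By \eqref{K},
\[
A_0(s)\sin\tau=-2\Delta\,\frac{\Delta\sin\tau-s\cos\tau}{\Delta^2+s^2}.
\]
Thus $A_0(s)$ has rank one, and its nonzero eigenvalue is $-2\Delta^2/(\Delta^2+s^2)$. This eigenvalue goes from $-8/5$ to $-2/5$ as $s$ runs over $[\Delta/2,2\Delta]$.

For small $\eps$, the operator $A_\eps(s)$ has exactly one eigenvalue near it, and that eigenvalue is simple. It is real because $A_\eps(s)$ is a real operator, and it is continuous in $s$ because $A_\eps(s)$ is norm continuous in $s$. So it equals $-1$ for some $s$. For this $s$, the kernel of $\mathcal L_\kappa$ is nontrivial. \qed

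\section{Proof of Theorem \ref{thm_inviscid}}\label{sec:main}

In this section we only use $p'<0<p''$. The norm of $L^2(\bbr)$ is denoted by $\|\cdot\|$.

\begin{proposition}\label{prop:visc}
Let $0<t_0<T$. Let $U$ be a piecewise $C^6$ solution of \eqref{Euler} on $[t_0/2,T]\times\bbr$, constant for large $|x|$, with $0<\underline v\le v\le\overline v$. Then for all small $\nu$, the system \eqref{NS} has a strong solution on $[t_0,T]$ such that $\underline v/2\le v^\nu\le2\overline v$ and
\[
\|U^\nu(t_0)-U(t_0)\|_{L^1}+\nu^2\|\partial_xv^\nu(t_0)\|^2+\sup_{t_0\le t\le T}\|U^\nu(t)-U(t)\|^2\le C\nu.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm_inviscid} from Proposition \ref{prop:visc}}
Let $U^a$ be given by Theorem \ref{thm_euler}. For each integer $j\ge2$, apply Proposition \ref{prop:visc} with $t_0=T/j$. We obtain solutions $U^{\nu,j}$ for $\nu<\nu_j$, with a constant $C_j$. Choose $j=j(\nu)\to\infty$ so slowly that $\nu<\nu_j$ and $C_j\nu\to0$. Set
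\[
U^\nu(t):=U^{\nu,j}(t+T/j),\qquad0\le t\le T/2.
\]
The bounds on $v^\nu$ do not depend on $j$, and $t\mapsto U^a(t)-U_0$ is uniformly continuous in $L^1\cap L^2$. Hence \eqref{prep} and \eqref{conv} hold. This proves the theorem, with $T/2$ in place of $T$. \qed

\subsection{Proof of Proposition \ref{prop:visc}}
Let $\Phi'(v)=\mu(v)/v$, and let $h^\nu:=u^\nu-\nu\Phi(v^\nu)_x$ be the effective velocity. In terms of a potential $\Psi=(Y,\Pi)$ with $\Psi_x=(v^\nu,h^\nu)$, the system \eqref{NS} reads
\[
\mathcal N_\nu(\Psi):=\Psi_t+F(\Psi_x)-\nu\big(\Phi(Y_x)_x,0\big)=0.
\]

\noindent{\it Step 1: Viscous profiles and corrector.}
Fix a shock $x=X(t)$, with speed $\sigma(t)\ne0$ and traces $U_\pm(t)$. Its profile $\tilde U(t,\xi)=(\tilde v,\tilde h)$ solves
\beq\label{profile}
F(\tilde U)-F(U_\pm)-\sigma(\tilde U-U_\pm)=\big(\Phi(\tilde v)_\xi,0\big),\qquad\tilde v(t,0)=\frac{v_-+v_+}2.
\eeq
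This system reduces to the scalar equation
\[
\sigma\,\Phi(\tilde v)_\xi=-\sigma^2(\tilde v-v_-)-\big(p(\tilde v)-p(v_-)\big).
\]
By convexity of $p$, the right-hand side is positive between $v_-$ and $v_+$, and has simple zeros at these points. So the profile exists for any amplitude, $\sigma\tilde v_\xi>0$, and $m:=|\tilde v_\xi|$ decays exponentially. For $\pm\xi\ge0$, $i\le1$ and $l\le3$,
\beq\label{tail}
|\partial_t^i\partial_\xi^l(\tilde U-U_\pm)|\le C(1+|\xi|)^i\,m.
\eeq
Let
\[
I(t):=\int_{-\infty}^0(\tilde U-U_-)\,d\xi+\int_0^\infty(\tilde U-U_+)\,d\xi.
\]

Let $\Psi^0$ be the continuous potential of $U$. We define a corrector $\Psi^1$, and a shift $s(t)$ for each shock, by
\beq\label{corr}
\left\{\begin{array}{ll}
\Psi^1_t+DF(U)\Psi^1_x=(\Phi(v)_x,0)&\mbox{away from the shocks},\\
{[\Psi^1]}+s\,[U]=I&\mbox{on each shock}.
\end{array}\right.
\eeq
Write $\Psi^1=(V^1,H^1)$. After eliminating $s$, the second line prescribes $[H^1+\sigma V^1]$. By the Lax inequalities, exactly one characteristic leaves the shock. Its amplitude enters $[H^1+\sigma V^1]$ with a coefficient which is a nonzero multiple of $1+|\sigma|/c$, as in \eqref{L}.

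Hence \eqref{corr} can be solved by characteristics \cite{LY}. We start from zero at time $t_0/2$, and multiply the right-hand sides by a smooth function of $t$ which vanishes near $t_0/2$ and equals $1$ on $[t_0,T]$. All compatibility conditions then hold. The solution is $C^3$ up to the shocks and compactly supported, and it satisfies \eqref{corr} on $[t_0,T]$.

\vskip0.2cm
\noindent{\it Step 2: The approximate solution.}
For each shock, put $\xi:=(x-X(t))/\nu-s(t)$. Let $\Psi_\pm^\nu$ be the restrictions of $\Psi^0+\nu\Psi^1$ to the two sides, with $\Psi^0$ and $\Psi^1$ extended across the shock as $C^4$ and $C^3$ functions. Let $\chi$ be smooth, with $\chi=0$ for $\xi\le-1$ and $\chi=1$ for $\xi\ge1$.

Define $\Psi^{\rm out}:=(1-\chi(\xi))\Psi_-^\nu+\chi(\xi)\Psi_+^\nu$ near each shock, and $\Psi^{\rm out}:=\Psi^0+\nu\Psi^1$ elsewhere. Set
\[
\hat\Psi:=\Psi^{\rm out}+\nu\sum\Theta(t,\xi),\qquad\Theta:=\int_{-\infty}^\xi(\tilde U-U_-)\,d\xi'-\chi(\xi)\big(\xi[U]+I\big),
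\]
where sums run over the shocks. The function $\Theta$ decays exponentially, and $\Theta_\xi=\tilde U-U_\pm$ for $\pm\xi\ge1$. Let
\[
(\hat v,\hat h):=\hat\Psi_x,\qquad r=(r_1,r_2):=\mathcal N_\nu(\hat\Psi).
\]
We claim that, for some $R,c_0>0$,
\beq\label{res}
|r|+\nu|r_x|\le C\nu^2\mathbf 1_{\{|x|\le R\}}+C\nu\sum m^{3/4},\qquad\hat v_t\le C-\frac{c_0}\nu\sum m.
\eeq

Consider first $|\xi|\le1+\sup|s|$. By \eqref{corr}, $\Psi_+^\nu-\Psi_-^\nu=\nu(\xi[U]+I)+O(\nu^2)$ there. Hence
\[
\hat\Psi=\Psi^0(t,X)+\nu\Big((\xi+s)U_-+\Psi^1_-(t,X)+\int_{-\infty}^\xi(\tilde U-U_-)\,d\xi'\Big)+O(\nu^2),
\]
where the remainder may be differentiated in $(t,\xi)$. It follows that
\[
\hat\Psi_x=\tilde U+O(\nu),\qquad(\partial_t+\sigma\partial_x)\hat\Psi=\sigma U_--F(U_-)+O(\nu).
\]
Then $r=O(\nu)$ by \eqref{profile}.

Outside these layers, $\Psi^{\rm out}=\Psi^0+\nu\Psi^1$, and $\mathcal N_\nu(\Psi^{\rm out})=O(\nu^2)$ by \eqref{corr}. Each term in the difference $\mathcal N_\nu(\hat\Psi)-\mathcal N_\nu(\Psi^{\rm out})$ contains a derivative of $\Theta$ as a factor. The terms containing $\nu\Theta_t$ or $\nu\dot s\,\Theta_\xi$ are $O(\nu(1+|\xi|)m)$ by \eqref{tail}. Replacing $\Psi^{\rm out}_x$ by $U_\pm(t)$ in the other terms costs the same amount. What is left vanishes by \eqref{profile}.

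In both regions, the same bounds hold for $\nu r_x$, and $\hat v_t=-\nu^{-1}\sum\sigma\tilde v_\xi+O(1)$. This proves \eqref{res}.

Now let $\hat u:=\hat h+\nu\Phi(\hat v)_x$, and $r_3:=r_2+\nu\Phi'(\hat v)\partial_xr_1$. Then
\beq\label{hat}
\left\{\begin{array}{l}
\hat v_t-\hat u_x=\partial_xr_1,\qquad\hat h_t+p(\hat v)_x=\partial_xr_2,\\
\hat u_t+p(\hat v)_x-\nu\big(\Phi'(\hat v)\hat u_x\big)_x=\partial_xr_3.
\end{array}\right.
\eeq
By \eqref{res}, $\|r\|^2+\|r_3\|^2+\nu^2\|r_x\|^2\le C\nu^3$. By construction, $\underline v-o(1)\le\hat v\le\overline v+o(1)$, the functions $\hat u$, $\hat h$ and $\nu\hat u_x$ are bounded, and
\beq\label{close}
\|(\hat v,\hat u)-U\|_{L^1}+\|(\hat v,\hat u)-U\|^2+\nu^2\|\hat v_x\|^2\le C\nu.
\eeq

\vskip0.2cm
\noindent{\it Step 3: Estimate on the antiderivatives.}
Let $U^\nu$ be the local strong solution of \eqref{NS} with datum $(\hat v,\hat u)(t_0)$. It can be continued as long as $v^\nu$ stays in a compact subset of $(0,\infty)$ and $\|v^\nu_x\|$ stays bounded (see, e.g., \cite{MV}). Let $\Psi$ be its potential with $\Psi(t_0)=\hat\Psi(t_0)$, and put
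\[
(V,H):=\Psi-\hat\Psi,\qquad W:=u^\nu-\hat u.
\]
These functions vanish at $t_0$ and belong to $L^2(\bbr)$. We work on the maximal interval where
\beq\label{boot}
\|V_x\|_{L^\infty}\le\nu^{1/8},\qquad\|H\|_{L^\infty}\le\nu^{9/8}.
\eeq
With $\hat c:=c(\hat v)=\sqrt{-p'(\hat v)}$, we have
\[
V_t-H_x=\nu\big(\Phi(v^\nu)-\Phi(\hat v)\big)_x-r_1,\qquad H_t-\hat c^2V_x=O(V_x^2)-r_2.
\]
Let $E:=\frac12\int(V^2+\hat c^{-2}H^2)\,dx$. Since $\hat c^{-2}$ is an increasing function of $\hat v$, \eqref{res} gives, for a new $c_0>0$,
\[
E'+c_0\nu\|V_x\|^2+\frac{c_0}\nu\sum\int mH^2\le CE+C\int\big(|H|V_x^2+|r_1V|+|r_2H|\big).
\]
The cubic term is absorbed thanks to \eqref{boot}. The part of \eqref{res} of size $\nu^2$ contributes at most $C(E+\nu^4)$. For the remaining part, Young's inequality gives, for any $\epsilon_1>0$,
\begin{align*}
\nu\int m^{3/4}|H|&\le\frac{\epsilon_1}\nu\int mH^2+C\nu^3\int m^{1/2}\,dx\le\frac{\epsilon_1}\nu\int mH^2+C\nu^4,\\
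\nu\int m^{3/4}|V|&\le C\nu^2\|V\|^{1/2}\|V_x\|^{1/2}\le\epsilon_1\nu\|V_x\|^2+\|V\|^2+C\nu^{7/2}.
\end{align*}
By Gronwall's inequality,
\beq\label{E}
\sup_tE+\nu\int\|V_x\|^2\,dt\le C\nu^{7/2}.
\eeq

\vskip0.2cm
\noindent{\it Step 4: Closing the estimates.}
Subtract \eqref{hat} from \eqref{NS}, and multiply the velocity equation by $W$. Since $\nu\hat u_x$ is bounded,
\[
\frac d{dt}\|W\|^2+c_0\nu\|W_x\|^2\le\frac C\nu\big(\|V_x\|^2+\|r_3\|^2\big).
\]
Also $\partial_tV_x=W_x-\partial_xr_1$, so
\[
\frac d{dt}\|V_x\|^2\le\frac2\nu\|V_x\|^2+\nu\|W_x\|^2+\nu\|r_x\|^2.
\]
With \eqref{E}, these inequalities yield
\beq\label{L2}
\sup_t\big(\|W\|+\|V_x\|\big)\le C\nu^{3/4}.
\eeq

Next, let $k:=-p'/\Phi'>0$. Then $-\nu p(v^\nu)_x=k(v^\nu)(u^\nu-h^\nu)$, and the same identity holds for $(\hat v,\hat u,\hat h)$. Therefore $H_x=h^\nu-\hat h$ solves the damped equation
\[
\nu\,\partial_tH_x+k(v^\nu)H_x=k(v^\nu)W+\big(k(v^\nu)-k(\hat v)\big)(\hat u-\hat h)-\nu\,\partial_xr_2.
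\]
Hence $\sup_t\|H_x\|\le C\nu^{3/4}$. It follows that
\[
\nu\big\|\big(\Phi(v^\nu)-\Phi(\hat v)\big)_x\big\|=\|W-H_x\|\le C\nu^{3/4}.
\]
The inequality $\|g\|_{L^\infty}^2\le2\|g\|\,\|g_x\|$, together with \eqref{E} and \eqref{L2}, now gives
\[
\|V_x\|_{L^\infty}\le C\nu^{1/4},\qquad\|H\|_{L^\infty}\le C\nu^{5/4}.
\]
For small $\nu$, this improves \eqref{boot}. So the solution exists and satisfies all these bounds up to time $T$. The proposition follows from \eqref{close} and \eqref{L2}. \qed

\appendix
\section{A linear estimate}

\begin{lemma}\label{lem:linear}
Let $k,K\ge1$. There exist $\rho_0$ and $C$, depending only on $k$ and $K$, with the following property. Suppose that $\lambda_\pm(\theta,z)$ and $B(\theta)$, defined for $\theta\le\theta_0$ and $0\le z\le1$, have $W^{k,\infty}$ norms at most $K$, and that $\pm\lambda_\pm\ge1/K$. If $\rho\ge\rho_0$ and $\|F\|_k+\|G\|_k<\infty$ in the norms \eqref{norm}, then the problem
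\[
(\partial_\theta+\lambda_\pm\partial_z)d_\pm=F_\pm,\qquad d_+=d_-\ \mbox{ on }z=0,\qquad d_-=Bd_++G\ \mbox{ on }z=1,
\]
has a unique solution with $\|d\|_0<\infty$. It satisfies
\[
\|d\|_j\le C\big(\rho^{-1}\|F\|_j+\|G\|_j\big)\qquad\mbox{for }j=0\mbox{ and }j=k.
\]
\end{lemma}
\begin{proof}
Follow a characteristic backward through its reflections. Each visit to $z=1$ multiplies the value by at most $K$, and two consecutive visits are separated by a time at least $2/K$. If $Ke^{-2\rho/K}\le1/2$, summing the geometric series gives uniqueness and the estimate for $j=0$.

For $j=k$, suppose first that all data are smooth, and that $F$ and $G$ vanish for very negative $\theta$. Then the same is true of $d$. Apply the case $j=0$ to $\rho^{-i}\partial_\theta^id$ for $i\le k$. The commutators with $\lambda_\pm$ and $B$ contribute at most $C\rho^{-1}\|d\|_k$. The derivatives involving $z$ are recovered one at a time from
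\[
\partial_zd_\pm=\lambda_\pm^{-1}(F_\pm-\partial_\theta d_\pm).
\]
We obtain
\[
\|d\|_k\le C\big(\rho^{-1}\|F\|_k+\|G\|_k+\rho^{-1}\|d\|_k\big),
\]
and the last term is absorbed for large $\rho$. The general case, including existence, follows by truncating and mollifying the data and passing to the limit.
\end{proof}

\end{document}
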